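\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\octs}{\mathbb O}
\newcommand{\G}{\mathbf G}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathbb T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{$D_4$ Modular Forms and Selmer Groups of Triple Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bloch--Kato Selmer group of the triple product of three newforms of balanced weights and trivial character, not all with complex multiplication. We prove that it is non-zero whenever the root number is $-1$, at any odd prime where the three forms are good and ordinary. This applies in particular to three elliptic curves over $\Q$. The Selmer class comes from the compact form of $D_4$. The exceptional theta correspondence attaches an algebraic modular form to a triple of newforms, and we deform this form $p$-adically.
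\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $f_1,f_2,f_3$ be newforms of trivial character, with even weights $k_i$ and levels $N_i$. The tensor product of their $p$-adic Galois representations has a self-dual twist $V$. Bloch and Kato \cite{BK} predict that the dimension of $H^1_f(\Q,V)$ is the order of vanishing of the triple product $L$-function at its center. When the root number $\epsilon$ is $-1$, the Selmer group should therefore be non-zero. The purpose of this paper is to prove this for ordinary primes and \emph{balanced} weights, meaning that each weight is less than the sum of the other two. The results are as follows.
\begin{itemize}
\item
Suppose that the weights are balanced, that not all the $f_i$ have complex multiplication, and that all three are ordinary at an odd prime $p\nmid N_1N_2N_3$. If $\epsilon=-1$, then $H^1_f(\Q,V)\neq0$ (Theorem \ref{Main}). Nothing is assumed about the residual representations, the ramification at the bad primes, or the order of vanishing.
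\item
Let $E_1,E_2,E_3$ be elliptic curves over $\Q$, not all CM, such that no prime is bad for all three. Then
$$H^1_f\bigl(\Q,\,V_pE_1\otimes V_pE_2\otimes V_pE_3(-1)\bigr)\neq 0$$
for every odd $p$ of good ordinary reduction for the three curves.
\end{itemize}

For a single ordinary newform, the corresponding statement is due to Nekov\'a\v{r} \cite{Ne1} and to Skinner and Urban \cite{SU1}. The methods of Bella\"iche--Chenevier \cite{BC1,BC2} and Skinner--Urban \cite{SU2} address representations which are automorphic and have distinct Hodge--Tate weights. But $V$ is known to come from $GL_8$ only in special cases, such as forms of level one \cite{Di}, and for elliptic curves its weights are repeated. The diagonal cycle gives a natural class in $H^1_f(\Q,V)$, which may vanish. Families of diagonal cycles \cite{DR,BSV} give a non-zero class provided that a certain $p$-adic $L$-function is not identically zero. To our knowledge that condition, and the statement proved here, have been open for general triples.

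Our starting point is Weissman's study \cite{We} of the form of $D_4$ which is compact at infinity and split at every prime. There an exceptional theta correspondence relates triples of holomorphic modular forms to algebraic modular forms of a special kind, which he calls \emph{centrifugal}. Their weight vanishes at the central node of the Dynkin diagram, and their unramified components are induced from characters of the parabolic subgroup $P_{1,1,1}$ belonging to that node. Such a form has a reducible Galois representation, and $V$ classifies extensions between two of its summands. We deform it so that the central weight becomes positive. The $P_{1,1,1}$-structure then provides the Selmer condition at $p$.

The strategy of deforming a non-tempered form and applying Ribet's lemma is that of \cite{SU1,BC1}. The idea that non-temperedness should control the monodromy in the family is due to Bella\"iche and Chenevier, who implement it with types for $GL_n$. We replace types by an inequality between weights, which works for arbitrary ramification. The closest earlier work that we know is Mundy's deformation on $G_2$ for the symmetric cube \cite{Mu}. The dual pair that we use was studied by Gross and Savin \cite{GrS}, and in the split case by Ginzburg, Jiang and Rallis \cite{GJR} and Wang \cite{Wa}.

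We use the theorems of Arthur \cite{Ar} and Ta\"ibi \cite{Ta}, and so inherit their reliance on the twisted weighted fundamental lemma; see the introduction of \cite{CG}. We obtain only the lower bound $1$ for the dimension, and we do not treat non-ordinary primes or unbalanced weights.

\section*{Background and notation}

Fix an odd prime $p$ and an isomorphism $\overline\Q_p\cong\C$. The coefficient field $L$ is a finite extension of $\Q_p$, which we enlarge when convenient. Put $N=N_1N_2N_3$, and assume $p\nmid N$. Let $\Gamma$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$, and let $\Gamma_\ell$ be the absolute Galois group of $\Q_\ell$. Frobenius elements are geometric, and parabolic induction is normalized.

Let $\chi$ be the cyclotomic character. Thus $L(1)$ has Hodge--Tate weight $-1$ and crystalline Frobenius $p^{-1}$. A character of $\Gamma_p$ has \emph{exponent} $m$ if it is an unramified twist of $\chi^m$.

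In a Weil--Deligne representation at $\ell$, a Frobenius eigenvalue of absolute value $\ell^{w/2}$ has \emph{weight} $w$. The representation is \emph{pure} of weight $w$ if its weights lie in $w+\Z$ and the $i$-th power of monodromy maps the part of weight $w+i$ isomorphically onto the part of weight $w-i$, for all $i\ge 0$. Tensor products of pure representations are pure, and so are extensions of pure representations of the same weight.

Let $\pi_i$ be the unitary automorphic representation of $f_i$. Let $V_i$ be its Galois representation, twisted so that $\det V_i=\chi$; it is pure of weight $-1$ at every $\ell\ne p$. We assume that $f_i$ is ordinary at $p$. Then $V_i$ has a $\Gamma_p$-stable line $V_i^+$ of exponent $k_i/2$. The crystalline Frobenius of this line is $\alpha_ip^{-1/2}$, where $|\alpha_i|=1$ and $v_p(\alpha_i)=(1-k_i)/2$. Put
\begin{align*}
V&=V_1\otimes V_2\otimes V_3(-1),\\
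V^+&=\bigl(V_1^+\otimes V_2^+\otimes V_3+V_1^+\otimes V_2\otimes V_3^++V_1\otimes V_2^+\otimes V_3^+\bigr)(-1).
\end{align*}
For balanced weights, the exponents of $V^+$ are positive and those of $V/V^+$ are not. By purity, $H^1(\Gamma_\ell,V)=0$ for $\ell\ne p$, and neither $1$ nor $p^{-1}$ is a crystalline Frobenius eigenvalue of $V$. This gives the usual description
\begin{equation}\label{Sel}
H^1_f(\Q,V)=\ker\bigl(H^1(\Gamma,V)\to H^1(\Gamma_p,V/V^+)\bigr).
\end{equation}

Let $\octs$ be the definite octonion algebra over $\Q$. Put $\G_c=Spin(\octs)$ and $\G=SO(\octs)$. These groups are compact over $\R$ and split over every $\Q_\ell$. A representation of $\G(\R)$ with highest weight $\lambda$ has infinitesimal character $\lambda+(3,2,1,0)$. Satake and Langlands parameters for $\G$ are always composed with the standard $8$-dimensional representation.

\section{Centrifugal modular forms}

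\subsection{Statement}
In the first three sections we assume:
\begin{quote}
(H)\quad $k_j+k_l-k_i\ge4$ whenever $\{i,j,l\}=\{1,2,3\}$; $k_1\ne k_2$; $f_1$ does not have CM; and $\epsilon=-1$.
\end{quote}
Define
$$A=V_3,\qquad B=V_1\otimes V_2(-1),\qquad C=V_3(-1).$$
Then $C$ is dual to $A$, and
$$\Hom(C,B)=V,\qquad \Hom(C,A)=A\otimes A.$$
The algebraic monodromy group of $V_1$ contains $SL_2$. Since $k_1\neq k_2$, the adjoint representations of $V_1$ and $V_2$ are not isomorphic on any open subgroup. By Goursat's lemma, $B$ is absolutely irreducible, as are $A$ and $C$. Put
$$h=(h_1,h_2,h_3,h_4)=\Bigl(\frac{k_1+k_2}2-1,\ \frac{k_3}2,\ \frac{k_3}2-1,\ \pm\frac{k_1-k_2}2\Bigr).$$
By (H), $h_1>h_2>h_3>|h_4|>0$. The exponents at $p$ are $h_2,-h_3$ for $A$; they are $h_3,-h_2$ for $C$; and they are $\pm h_1,\pm h_4$ for $B$. In particular, all eight are distinct.

\begin{prop}\label{Cent}
For some choice of the sign of $h_4$, there is an automorphic representation $\pi$ of $\G(\A)$ with the following properties.
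\begin{enumerate}
\item $\pi_\infty$ has infinitesimal character $h$.
\item For $\ell\nmid N$, $\pi_\ell$ is spherical, and its Satake parameter consists of the Frobenius eigenvalues of $A\oplus B\oplus C$ (crystalline if $\ell=p$).
\item For $\ell\mid N$, $\pi_\ell$ is not tempered.
\end{enumerate}
\end{prop}

The relation $h_2-h_3=1$ says that $\pi_\infty$ is centrifugal. When $\gcd(N_1,N_2,N_3)=1$, we construct $\pi$ as a theta lift, with no use of the trace formula. In general we obtain it from the multiplicity formula.

\subsection{The local correspondence}
Let $\mathbf E$ be the adjoint group of type $E_7$ which has real rank $3$ and is split at every prime. Let $\Pi$ be its minimal automorphic representation, generated by Kim's modular form of weight $4$ \cite{Kim,GrS}. We use the dual pair $SL_2^3\times\G_c\to\mathbf E$. The centralizer of the third $SL_2$ is a form of $Spin_{12}$, attached to the quadratic space $\mathbb U=M_2(\Q)\perp\octs$.

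The dual pair extends to a homomorphism $\mathbf R\to\mathbf E$, trivial on the connected center, where
$$\mathbf R=\{(g_1,g_2,g_3,y)\in GL_2^3\times GSpin(\octs):\ \det g_1=\det g_2,\ \det g_3=\nu(y)\det g_1\}.$$
Here $\nu$ is the spinor norm, and $(g_1,g_2)$ is viewed in $GSpin(M_2(\Q))$.

\begin{lem}\label{Loc}
Let $\pi_\ell$ be an irreducible representation of $\G(\Q_\ell)$. Suppose that $\Pi_\ell\otimes(\pi_{1,\ell}\boxtimes\pi_{2,\ell}\boxtimes\pi_{3,\ell}\boxtimes\pi_\ell)^\vee$ carries a non-zero $\mathbf R(\Q_\ell)$-invariant functional. If some $\pi_{i,\ell}$ is unramified, then $\pi_\ell$ is not tempered. If $\ell\nmid N$ and $\pi_\ell$ is spherical, its Satake parameter is as in Proposition \ref{Cent}.
\end{lem}
\proof
First suppose that $\pi_{3,\ell}=\mu\times\mu^{-1}$, with $\mu$ unramified and unitary. The normalized Jacquet module of $\Pi_\ell$ for the third $SL_2$ is given by \cite[Theorem 6.1]{MS}; see also \cite[\S4]{GS}. It has a submodule $C_c^\infty(\Omega)$, where $\Omega$ is the cone of non-zero pure spinors of $\mathbb U$, with the unitarily normalized geometric action. On the quotient, the torus of $SL_2$ acts by $|\cdot|^3$ and $|\cdot|^5$. These characters are not unitary, so only the cone contributes. After possibly inverting $\mu$, the $SL_2$-coinvariants of $\Pi_\ell\otimes\pi_{3,\ell}^\vee$ are therefore a quotient of
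$$I(\mu)=\Ind^{SO(\mathbb U)}(\mu\circ{\det}_6),$$
induced from the stabilizer of a maximal isotropic subspace. Thus $I(\mu)$ has a quotient $\sigma\boxtimes\pi_\ell$. Here $\sigma$ is a constituent of $\pi_{1,\ell}\boxtimes\pi_{2,\ell}$ on $SO_4=SO(M_2(\Q_\ell))$, and it is tempered.

Filter $I(\mu)$ by the dimension $j\in\{0,1,2\}$ of the intersection of the isotropic subspace with $M_2(\Q_\ell)$. The $j$-th graded piece is induced to $SO_4\times SO_8$ from the representation
$$\mu|{\det}_j|^{(j+2)/2}\ \boxtimes\ \mu|{\det}_{j+2}|^{j/2}\ \boxtimes\ C_c^\infty(SO_{4-2j})$$
of the Levi subgroup $GL_j\times GL_{j+2}\times SO_{4-2j}\times SO_{4-2j}$. For $j>0$, the exponent on $GL_j$ is positive. By Casselman's criterion, the tempered representation $\sigma$ is not a quotient of such an induced representation. So $\pi_\ell$ is a quotient of
$$\Ind_{GL_2\times SO_4}^{SO_8}(\mu\circ\det\boxtimes\,\sigma^\vee).$$
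This gives the Satake parameter. The induced representation is unitary, so $\pi_\ell$ is also a subrepresentation of it. It therefore has an exponent beginning with $\mu|\cdot|^{-1/2}$, and it is not tempered.

If instead $\pi_{1,\ell}$ or $\pi_{2,\ell}$ is unramified, restrict the functional to $SL_2^3\times\G_c$. Triality moves the unramified factor to the third position. An invariant functional for $Spin_4\times Spin_8$ gives one for $SO_4\times SO_8$ after a suitable choice of extensions, since the cokernels are finite abelian groups. Temperedness is unaffected by these restrictions and extensions, so the same argument applies.
\qed

\subsection{The global lift}
Suppose that $\gcd(N_1,N_2,N_3)=1$. Let $\mathbf R_0$ be the subgroup $y=1$ of $\mathbf R$. For $\theta\in\Pi$ and $\Phi\in\pi_1\otimes\pi_2\otimes\pi_3$, define
$$\Theta(\theta,\Phi)(y)=\int\theta(rr_y)\,\overline{\Phi(rr_y)}\,dr.$$
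Here $r_y\in\mathbf R(\A)$ lies above $y$, and $r$ runs over $\mathbf R_0(\Q)\backslash\mathbf R_0(\A)$ modulo the center. This is an automorphic form on $\G$. Put $\omega_i=(k_j+k_l-k_i)/2-2\ge0$.

\begin{lem}\label{Glob}
There are $\theta$ and $\Phi$, spherical at all $\ell\nmid N$, with $\Theta(\theta,\Phi)\ne0$.
\end{lem}
\proof
We show that the period over $G_2=\mathrm{Aut}(\octs)$ is non-zero. The centralizer of $G_2$ in $\mathbf E$ is $PGSp_6$, which contains the image of $\mathbf R_0$.

The $G_2$-period of Kim's form is a Siegel modular form of degree $3$, weight $4$ and level one, with constant term $1$. The space of such forms has dimension one \cite{Ts}. So the period is the Siegel Eisenstein series of weight $4$, which is regular at this point \cite{Sh}. At this point the spherical vector generates each non-archimedean degenerate principal series \cite{KR}. Translating and differentiating, we obtain as a $G_2$-period an Eisenstein series whose section is arbitrary at $\ell\mid N$, and is any derivative of the weight $4$ section at infinity.

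The $G_2$-period of $\Theta(\theta,\Phi)$ is then Garrett's integral \cite{Ga,PSR}. It equals
$$\frac{L^N(3/2,\pi_1\times\pi_2\times\pi_3)}{\zeta^N(4)\zeta^N(6)}\prod_{v\mid N\infty}Z_v .$$
The Euler product converges absolutely and is non-zero. For $\ell\mid N$, a suitable section supported on the open $\mathbf R_0$-orbit makes $Z_\ell\ne0$.

At infinity, the weight $4$ section generates a holomorphic discrete series, realized on polynomials in a symmetric matrix $(z_{ij})$. The monomial $z_{23}^{\omega_1}z_{13}^{\omega_2}z_{12}^{\omega_3}$ is a lowest weight vector for $SL_2(\R)^3$, of weight $(k_1,k_2,k_3)$. The corresponding section restricts, on the open orbit, to a holomorphic function on three copies of the upper half-plane. The stabilizer of the base point contains the translations with sum zero and the diagonal dilations. This forces the function to be
$$c\,(z_1+z_2+z_3)^{2-(k_1+k_2+k_3)/2}.$$
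The section is real analytic and non-zero, so $c\ne0$. The integral $Z_\infty$ is the Petersson pairing of this function with $e^{2\pi i(z_1+z_2+z_3)}$. It is $c$ times a non-zero quotient of Gamma values.
\qed

Let $\pi$ be an irreducible constituent of the representation generated by this lift. By \cite[Proposition 3.3]{GrS}, recalled in \cite[\S4.1]{We}, $\pi_\infty$ is the centrifugal representation with labels $\omega_1,\omega_2,\omega_3$ at the outer nodes. Its infinitesimal character is $h$. Lemma \ref{Loc} now proves Proposition \ref{Cent} when $\gcd(N_1,N_2,N_3)=1$.

\subsection{Arbitrary levels}
By Ramakrishnan \cite{Ra}, $\pi_1\boxtimes\pi_2$ is a cuspidal representation of $GL_4$, of orthogonal type and with trivial central character. Consider the Arthur parameter
$$\psi=(\pi_1\boxtimes\pi_2)[1]\boxplus\pi_3[2].$$
Its component group has order two. It is generated by the element $s$ acting by $-1$ on the second summand, and Arthur's character takes the value $\epsilon$ at $s$.

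Ta\"ibi's theorem \cite[Theorem 4.0.1]{Ta} gives the multiplicity formula for $\G$, up to outer automorphism at each place. A product $\pi$ of members of the local packets of $\psi$ is automorphic if $\prod_v\langle s,\pi_v\rangle=\epsilon$. The real packet consists of the representation with infinitesimal character $h$. The sign rule of \cite[Theorem 8.5.2]{CL} assigns to a summand of dimension $4$ with even $SL_2$-factor the value $\langle s,\pi_\infty\rangle=(-1)^{4/4}=-1$.

At a prime $\ell$, the packet contains the $L$-packet of the associated Langlands parameter \cite[Proposition 7.4.1]{Ar}. Take the member with trivial character. It is spherical for $\ell\nmid N$. It is never tempered, since that Langlands parameter contains the unbounded summand $\pi_{3,\ell}|\cdot|^{1/2}$. As $\epsilon=-1$, the product is automorphic. This proves Proposition \ref{Cent} in general.

\section{A family of modular forms on $\G$}

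\subsection{The refinement}
Write an unramified character of the split torus of $\G(\Q_p)$ as $(\varphi_1,\dots,\varphi_4)$, by its values at $p$. Suppose that it occurs in the normalized Jacquet module of $\pi'_p$, where $\pi'$ is automorphic with infinitesimal character $h'$. Then the integrally normalized Atkin--Lehner operators $U_j$, attached to the cocharacters $e_1+\dots+e_j$, have an Iwahori-fixed eigenvector with eigenvalues
\begin{equation}\label{Up}
u_j=p^{h'_1+\dots+h'_j}\varphi_1\cdots\varphi_j .
\end{equation}

\begin{lem}\label{Ref}
For a suitable sign, the Jacquet module of $\pi_p$ contains
$$(\varphi_1,\dots,\varphi_4)=\bigl(\alpha_1\alpha_2,\ \alpha_3p^{1/2},\ \alpha_3p^{-1/2},\ (\alpha_1/\alpha_2)^{\pm1}\bigr).$$
For this character, $u_1$ and $u_3$ are $p$-adic units.
\end{lem}
\proof
The parabolic $P_{1,1,1}$ has Levi subgroup $GL_1\times GL_2\times GL_1$. Induce from it the unitary character $(\varphi_1,\mu\circ\det,\varphi_4)$, where $\mu(p)=\alpha_3$. The result is semisimple. For the right sign its spherical constituent has the Satake parameter of $\pi_p$, so $\pi_p$ is a subrepresentation of it. Since $\mu\circ\det\subset\mu|\cdot|^{-1/2}\times\mu|\cdot|^{1/2}$, Frobenius reciprocity gives the first claim. The second follows from $v_p(\alpha_i)=(1-k_i)/2$.
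\qed

The order of the two middle entries is important. The number $\varphi_2=\alpha_3p^{1/2}$ is the crystalline Frobenius of $V_3^+(-1)\subset C$, and not that of $V_3^+\subset A$.

\subsection{The family}
Choose a level $K=\prod K_\ell$ with $\pi^K\ne0$, which is hyperspecial outside $Np$ and Iwahori at $p$. Let $\TT$ be the commutative algebra generated by the spherical Hecke algebras outside $Np$ and by the Atkin--Lehner algebra at $p$. For $\ell\mid N$, let $\HH_\ell$ be the full Hecke algebra of level $K_\ell$. Put $\HH=\TT\otimes\bigotimes_{\ell\mid N}\HH_\ell$. The representation $\pi$ and Lemma \ref{Ref} determine a simple $\HH$-module $\Sigma$.

We vary the infinitesimal character along the line
$$h(t)=h+t\,(4,3,2,1).$$
Fix a slope bound which exceeds the slope of $\Sigma$. The theory of overconvergent algebraic modular forms \cite{Ch,Lo} provides a closed disc $D$ about $t=0$ and a finite free $\OO(D)$-module $\mathcal M$ with an action of $\HH$. For integers $t\ge0$ in $D$ which are divisible by $p-1$, the fiber $\mathcal M_t$ contains the classical forms of level $K$, infinitesimal character $h(t)$, and slope within the bound. When $t$ is large, it consists exactly of these forms.

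\begin{prop}\label{Fam}
There exist a closed disc $X$ with center $x_0$, a non-constant map $t:X\to D$ with $t(x_0)=0$, and a finite free $\OO(X)$-module $M$ with an action of $\HH$, such that the following hold.
\begin{enumerate}
\item $\TT$ acts on $M$ through a homomorphism $\TT\to\OO(X)$.
\item $\Sigma$ is a composition factor of $M_{x_0}$.
\item There are points $x_n\to x_0$ in $X(L)$ such that the $t_n=t(x_n)$ are multiples of $p-1$ tending to $+\infty$, and every composition factor of $M_{x_n}$ comes from an automorphic representation with infinitesimal character $h(t_n)$.
\end{enumerate}
\end{prop}
\proof
The image of $\TT\otimes\OO(D)$ in $\End(\mathcal M)$ is finite and torsion-free over $\OO(D)$. Filter $\mathcal M$ by saturated $\HH$-submodules, so that this algebra acts on each graded piece through an integral domain. Choose a graded piece whose fiber at $0$ has $\Sigma$ as a composition factor.

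Replace this piece by the module that it generates over the normalization of the domain. This changes only finitely many fibers, and by the Brauer--Nesbitt theorem it does not change their composition factors. We now have a vector bundle on a smooth curve, finite and flat over $D$. The module $\Sigma$ occurs in its fiber at some point $x_0$ above $0$. Take for $X$ a small disc about $x_0$.

The map $t$ is open. So we may choose points $x_n\to x_0$ above integers which tend to $0$ in $\Z_p$ and to $+\infty$ in $\R$. These points have bounded degree, and so they are all defined over one finite extension.
\qed

The proposition remains true if we pass to a subsequence, shrink $X$, or replace $X$ by a small disc in a finite smooth cover. We shall do so freely.

\subsection{Galois representations}
We need the following known result.

\begin{thm}\label{Gal}
Let $\pi'$ be an automorphic representation of $\G(\A)$ whose infinitesimal character $h'$ satisfies $h'_j-h'_{j+1}\ge2$ for $j\le3$ and $h_4'\ge2$. Then every $\pi'_\ell$ is tempered. There is a semisimple orthogonal Galois representation $\rho_{\pi'}$ of dimension $8$, de Rham at $p$ with Hodge--Tate weights $\pm h'_j$, whose Frobenius-semisimplified Weil--Deligne representation at each $\ell\ne p$ is the parameter of $\pi'_\ell$. If the parameter of $\pi'_p$ is unramified, then $\rho_{\pi'}$ is crystalline with the corresponding Frobenius eigenvalues.
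\end{thm}

Indeed, $\pi'$ has an Arthur parameter by \cite{Ar,Ta}. No two of the numbers $\pm h'_j$ differ by $1$, so this parameter is trivial on Arthur's $SL_2$. It is thus a sum of self-dual cuspidal representations which are regular algebraic up to twist. To these one applies \cite[Theorem 2.1.1]{BLGGT}, which includes the results of \cite{Ca} on temperedness and monodromy and of \cite{BC3} on the sign.

The theorem applies at $x_n$ for large $n$. The traces of the resulting representations interpolate to a continuous pseudocharacter $\Gamma\to\OO(X)$ \cite[\S7.1]{Ch}. After passing to a finite cover, this is the trace of a continuous representation on a free $\OO(X)$-module \cite[Lemma 7.8.11]{BC2}. We may assume that its generic fiber $\rho$ is a direct sum of absolutely irreducible representations.

By a \emph{lattice} we mean a $\Gamma$-stable free $\OO(X)$-module spanning $\rho$, or a summand of $\rho$. A bar denotes the fiber at $x_0$. By Proposition \ref{Cent}, the fiber $\bar\Lambda$ of any lattice in $\rho$ has composition factors $A,B,C$. For large $n$, each irreducible summand of $\rho$ stays irreducible at $x_n$, and the fiber $\rho_{x_n}$ is the representation of Theorem \ref{Gal}.

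\subsection{The flag at $p$}

\begin{prop}\label{Flag}
The representation $\rho$ has a $\Gamma_p$-stable flag $\F^1\subset\F^3\subset\F^7$, with dimensions as indicated. For every lattice $\Lambda$ in $\rho$, the induced flag on $\bar\Lambda$ has the following properties.
\begin{enumerate}
\item $\bar\F^1$ has exponent $h_1$, the constituents of $\bar\F^3$ have exponents $h_1,h_2,h_3$, and $\bar\Lambda/\bar\F^7$ has exponent $-h_1$.
\item $\alpha_3p^{1/2}$ is an eigenvalue of Frobenius on $D_{cris}(\bar\F^3/\bar\F^1)$.
\end{enumerate}
\end{prop}
\proof
After shrinking $X$, the eigenvalues $u_j\in\OO(X)$ have constant valuation. Define $\varphi_j(x_n)$ by \eqref{Up}. Then $v_p(\varphi_j(x_n))=-h_j(t_n)+O(1)$. For large $n$, no two of the eight numbers $\varphi_j(x_n)^{\pm1}$ have ratio $p$. The tempered component at $p$ of a form at $x_n$ is therefore a summand of an unramified principal series. So $\rho_{x_n}$ is crystalline, with these eight eigenvalues.

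Since $u_1$ and $u_3$ are units, the Newton and Hodge polygons of $\rho_{x_n}$ meet at the vertices $1$, $3$ and $7$. By weak admissibility, $\rho_{x_n}$ has $\Gamma_p$-stable subspaces of these dimensions, forming a flag. For $j=1,3$, the determinant of the $j$-dimensional subspace is the value at $x_n$ of the character
$$\psi_j=\chi^{h_1(t)+\dots+h_j(t)}\,\mathrm{unr}(u_j):\Gamma_p\to\OO(X)^\times .$$
The quotient by the $7$-dimensional subspace is the value of $\psi_1^{-1}$. These conditions determine the flag, because the Hodge--Tate weights are distinct.

The stable flags satisfying these three conditions form a projective scheme over $\OO(X)$. Its image is closed and contains infinitely many points, so it contains the generic point. After a finite cover we obtain a flag in $\rho$. Intersecting it with $\Lambda$ gives direct summands, since $\OO(X)$ is a principal ideal domain. The eight exponents of $\bar\Lambda$ are distinct, so the values of $\psi_1$ and $\psi_3$ at $x_0$ force (1).

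For (2), twist the rank two module $(\Lambda\cap\F^3)/(\Lambda\cap\F^1)$ by $\chi^{-h_2(t)}$. At $x_n$ it is crystalline with Hodge--Tate weights $0$ and $1+t_n$, and $u_2/u_1$ is one of its Frobenius eigenvalues. Kisin's theorem states that if a free family has such a crystalline period, with analytic eigenvalue, at points accumulating at $x_0$ where the smallest weight is $0$ and the other weights tend to infinity, then it has such a period at $x_0$; see \cite[Corollary 5.16]{Kis} and \cite[Theorem 3.3.3]{BC2}. Untwisting gives the eigenvalue $p^{-h_2}u_2(x_0)/u_1(x_0)=\alpha_3p^{1/2}$.
\qed

\section{Extensions}

\subsection{The lattice}
Let $\mathcal R$ be the completed local ring of $X$ at $x_0$. Every stable $\mathcal R$-lattice is the completion of a lattice. Let $\rho'$ be the irreducible summand of $\rho$ whose reduction contains $C$.

\begin{lem}\label{Lat}
The representation $\rho'$ is orthogonal, and its reduction contains $A$. It has a lattice $\Lambda'$ whose fiber has a quotient $W$ which is a non-split extension of $C$ by $A$ or by $B$.
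\end{lem}
\proof
Suppose that $\rho'$ has dimension $2$. At $x_n$ its determinant is a de Rham character of $\Gamma$, pure of weight $0$, and so it has Hodge--Tate weight $0$. By continuity the same holds at $x_0$. This contradicts $\det C=\chi^{-1}$.

Thus the reduction of $\rho'$ contains $A$ or $B$. Since $\rho$ is self-dual, the dual of $\rho'$ is also a summand of $\rho$. The two have a residual constituent in common, and so they are equal. Hence the reduction of $\rho'$ contains $A$. At $x_n$, the representation $\rho'$ specializes to a self-dual irreducible summand of multiplicity one in an orthogonal representation. That summand is orthogonal, and therefore so is $\rho'$.

Lift to the image of $\mathcal R[\Gamma]$ the idempotent $e$ belonging to $C$. Starting from any stable lattice $\Lambda_0$, let $\Lambda'$ be generated by $e\Lambda_0$. The only irreducible quotient of $\bar\Lambda'$ is $C$, and $\bar\Lambda'\ne C$. Any quotient of length two will serve as $W$.
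\qed

If $\rho'=\rho$, put $\Lambda=\Lambda'$. Otherwise the remaining summand of $\rho$ reduces to $B$, and we add a lattice in it to obtain $\Lambda$. In both cases $W$ is a quotient of $\bar\Lambda$.

\begin{lem}\label{Kum}
If $W$ is an extension of $C$ by $A$, then $W\cong V_3\otimes Y$, where $Y$ is a non-split extension of $L(-1)$ by $L$.
\end{lem}
\proof
We work over $\mathcal R$. Let $S$ be the image of $\mathcal R[\Gamma]$ in $\End(\Lambda')$. The adjoint involution $*$ of the symmetric form preserves $S$, since $g^*=g^{-1}$ for $g\in\Gamma$. By \cite[Lemma 1.8.2]{BC2}, the idempotents of $A,B,C$ lift to orthogonal idempotents $e_A,e_B,e_C\in S$, with sum $1$ and $e_A^*=e_C$. Here $e_B=0$ if $B$ does not occur. Write $\Lambda_A=e_A\Lambda'$ and $g_{AC}=e_Age_C$, and so on.

By Nakayama's lemma, $e_ASe_A=\End(\Lambda_A)$ and $e_CSe_C=\End(\Lambda_C)$. The involution exchanges these orders. So we may scale the form to pair $\Lambda_A$ and $\Lambda_C$ perfectly.

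The kernel of $\bar\Lambda'\to W$ is $\bar\Lambda_B$. It is stable, so $g_{AB}$ reduces to zero. The $(A,C)$ block of the equation $gg^*=1$ therefore reduces to
$$g_{AA}\,g_{AC}^*+g_{AC}\,g_{AA}^*=0 .$$
Also $g_{AA}^*$ reduces to $g_{CC}^{-1}$. So the cocycle $\xi(g)=g_{AC}g_{CC}^{-1}$ of $W$ satisfies $\xi+\xi^*=0$. As the form is symmetric, $\xi$ takes its values in $\bigwedge^2A=L(1)$. This is the line in $\Hom(C,A)$ which classifies the extensions $V_3\otimes Y$.
\qed

By Kummer theory, the class of such a $Y$ is a non-zero element
$$\kappa\in H^1(\Gamma,L(1))=\Z[1/Np]^\times\otimes L .$$
We will show that all its valuations vanish, which is absurd.

\subsection{The valuation at $p$}

\begin{lem}\label{AtP}
In the situation of Lemma \ref{Kum}, $v_p(\kappa)=0$.
\end{lem}
\proof
The kernel of $\bar\Lambda\to W$ is $B$. By Proposition \ref{Flag}(1), $\bar\F^3/\bar\F^1$ maps isomorphically onto the $\Gamma_p$-subrepresentation of $W$ with exponents $h_2,h_3$. This subrepresentation is $V_3^+\otimes Y$. Its subobject $V_3^+$ supplies a crystalline period with eigenvalue $\alpha_3p^{-1/2}$. Proposition \ref{Flag}(2) supplies a period with the different eigenvalue $\alpha_3p^{1/2}$. So $Y$ is crystalline, which means that $v_p(\kappa)=0$.
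\qed

\subsection{The valuations at the bad primes}
Fix $\ell\mid N$. For a Weil--Deligne representation $r$, let $w(r)$ be the sum of the squares of its weights. If its monodromy has Jordan blocks of sizes $d_1,d_2,\dots$, put $m(r)=\sum(d_i^3-d_i)/3$.

In the Frobenius semisimplification, a block of size $d$ has weights $c+d-1,\ c+d-3,\dots,\ c-d+1$, for some center $c$. Summing their squares gives
\begin{equation}\label{Ineq}
w(r)=m(r)+\sum_i d_ic_i^2 .
\end{equation}
So $w(r)\ge m(r)$, with equality exactly when $r$ is pure of weight $0$. Moreover $m$ is monotone for the dominance order on partitions. It can therefore only decrease when a nilpotent matrix is specialized.

\begin{lem}\label{AtL}
In the situation of Lemma \ref{Kum}, $v_\ell(\kappa)=0$.
\end{lem}
\proof
Suppose not. Then $Y$ has non-zero monodromy at $\ell$, and it is pure of weight $1$. Hence $W=V_3\otimes Y$ is pure of weight $0$, as is $B$. So the Weil--Deligne representation $r_0$ of $\bar\Lambda$ is pure of weight $0$.

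Let $r_n$ be the Frobenius-semisimplified Weil--Deligne representation at $x_n$. There is a single monodromy operator on $\Lambda$, which specializes to the monodromy at each point \cite[Lemma 7.8.14]{BC2}. For large $n$ it has its generic Jordan type at $x_n$. Therefore
\begin{equation}\label{Mono}
m(r_n)\ge m(r_0)=w(r_0).
\end{equation}

By Theorem \ref{Gal}, each composition factor of $M_{x_n}$, as an $\HH_\ell$-module, comes from a tempered representation with parameter $r_n$. Such a representation is a summand of $\Ind(\delta\otimes\eta)$. Here $\delta$ is a unitary discrete series of a Levi subgroup $GL_{a_1}\times\dots\times GL_{a_q}\times SO_{2b}$, and $\eta$ is an unramified character. Its parameter is
$$r(\delta,\eta)=\bigoplus_{i=1}^q\bigl(r_{\delta_i}\otimes\eta_i\ \oplus\ r_{\delta_i}^\vee\otimes\eta_i^{-1}\bigr)\ \oplus\ r_{\delta_0},$$
by \cite[Theorem 1.5.1]{Ar} and the construction of tempered packets there. We use the same notation when $\eta$ is not unitary.

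Up to unramified twist, only finitely many $\delta$ give rise to $K_\ell$-fixed vectors \cite[Th\'eor\`eme VIII.1.2]{Wal}. Pass to a subsequence. We then have a fixed finite list $\delta^{(j)}$, and characters $\eta_n^{(j)}$ with $r(\delta^{(j)},\eta_n^{(j)})=r_n$, such that every composition factor of $M_{x_n}$ occurs in
$$I_n=\bigoplus_j\Ind\bigl(\delta^{(j)}\otimes\eta^{(j)}_n\bigr)^{K_\ell}.$$
Up to fixed constants, the coordinates of $\eta_n^{(j)}$ are Frobenius eigenvalues of $\rho_{x_n}$. These eigenvalues are $p$-adic units of degree at most $8$ over $L$. Passing again to a subsequence, we may assume that $\eta_n^{(j)}$ converges $p$-adically to a character $\eta^{(j)}$. Let $I_\infty$ be the corresponding $\HH_\ell$-module.

The representation $r=r(\delta^{(j)},\eta^{(j)})$ has the Frobenius eigenvalues of $r_0$, by continuity. It has the Jordan type of $r_n$, by construction. So \eqref{Mono} gives
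$$w(r)=w(r_0)\le m(r_n)=m(r).$$
By \eqref{Ineq}, $r$ is pure of weight $0$. Thus each $\eta^{(j)}$ is unitary, and every composition factor of $I_\infty$ is tempered.

But $\pi_\ell$ is not tempered. By the density theorem, some $T\in\HH_\ell$ acts as $1$ on $\pi_\ell^{K_\ell}$ and as $0$ on every composition factor of $I_\infty$. The characteristic polynomial of $T$ on $M_{x_n}$ divides a fixed power of its characteristic polynomial on $I_n$. The latter has coefficients which are regular functions of the $\eta_n^{(j)}$. Taking the limit, we find that $T$ is nilpotent on $M_{x_0}$. This contradicts Proposition \ref{Fam}(2).
\qed

\subsection{The Selmer class}

\begin{thm}\label{Reg}
Under hypothesis {\rm(H)}, $H^1_f(\Q,V)\ne0$.
\end{thm}
\proof
Lemmas \ref{Kum}, \ref{AtP} and \ref{AtL} show that $W$ is not an extension of $C$ by $A$. It is therefore a non-split extension of $C$ by $B$, and it defines a non-zero class in $H^1(\Gamma,V)$. It remains to check the condition at $p$ in \eqref{Sel}.

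Let $W^3\subset W^7$ be the images in $W$ of $\bar\F^3\subset\bar\F^7$. By Proposition \ref{Flag}(1), $W^3$ maps onto $C^+=V_3^+(-1)$, and $W^7$ maps onto $C$. Comparing exponents, we also find
\begin{align*}
B\cap W^3&=V_1^+\otimes V_2^+(-1),\\
B\cap W^7&=(V_1^+\otimes V_2+V_1\otimes V_2^+)(-1).
\end{align*}
Choose a linear section $C\to W^7$ which maps $C^+$ into $W^3$. On $\Gamma_p$, the resulting cocycle takes its values in
$$\{\xi\in\Hom(C,B):\ \xi(C)\subset B\cap W^7,\ \ \xi(C^+)\subset B\cap W^3\}.$$
The annihilator of $C^+$ in $C^\vee=V_3$ is $V_3^+$. So this space is
$$(B\cap W^7)\otimes V_3^++(B\cap W^3)\otimes V_3=V^+ .$$
The class therefore lies in $H^1_f(\Q,V)$.
\qed

\section{Small weights and examples}

\subsection{Hida families}
Three forms of weight $2$ do not satisfy (H), and they have no centrifugal lift. We reach them by semicontinuity.

\begin{thm}\label{Main}
Let $f_1,f_2,f_3$ be newforms of trivial character and balanced even weights, not all with complex multiplication. Let $p$ be an odd prime, not dividing their levels, at which all three are ordinary. If the root number of the triple product is $-1$, then $H^1_f(\Q,V)\ne0$.
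\end{thm}
\proof
We may assume that $f_1$ does not have CM. Hida's families are \'etale over weight space at classical points of weight at least $2$ \cite{Hi}. Over a small disc $D'$ about $t=0$, we thus have families $V_{i,t}$ of determinant $\chi$, with $\Gamma_p$-stable lines $V_{i,t}^+$, which specialize to $V_i$ at $t=0$. At the positive multiples $t$ of $p-1$ in $D'$, they come from ordinary newforms $f_{i,t}$ of level $N_i$ and trivial character, with weights
$$(k_1+8t,\ k_2+4t,\ k_3+6t).$$

We claim that (H) holds for all but finitely many of these $t$. The conditions on the weights are clear. If infinitely many $f_{1,t}$ had CM, the family would be isomorphic to a quadratic twist of itself, and $f_1$ would have CM.

The root number at infinity is $-1$ for all balanced weights, and at $p$ it is $1$. At $\ell\mid N$, the fiber at $t=0$ is pure, so the monodromy has constant Jordan type near $t=0$. The local root number is then given by an analytic function of $t$. Its square is $1$, so it is constant after shrinking $D'$; compare \cite{Ne2}. This proves the claim.

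Consider the Selmer complex of the family $V_t$, namely the mapping fiber of
$$R\Gamma(\Gamma,V_t)\to R\Gamma(\Gamma_p,V_t/V_t^+).$$
It is a perfect complex over $\OO(D')$, and its formation commutes with specialization \cite{Ne1,Po}. At $t=0$ and at the integers above, $H^0(\Gamma_p,V_t/V_t^+)=0$ by purity. By \eqref{Sel}, the first cohomology of the fiber at these points is $H^1_f(\Q,V_t)$.

The dimension of the first cohomology of the fibers of a perfect complex on $D'$ takes its minimum value outside a finite set. By Theorem \ref{Reg}, it is positive at infinitely many points. It is therefore positive at $t=0$.
\qed

\subsection{Elliptic curves}
Suppose that one of the $\pi_{i,\ell}$ is an unramified representation $\mu\times\mu^{-1}$. The local parameter of the triple product is then the sum of a $4$-dimensional representation and its dual, each with unramified determinant. Its root number is $1$. So balanced triples with $\gcd(N_1,N_2,N_3)=1$ always have $\epsilon=-1$. This gives the following.

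\begin{cor}
Let $E_1,E_2,E_3$ be elliptic curves over $\Q$, not all with complex multiplication. Let $p$ be an odd prime of good ordinary reduction for all three. If the root number of the triple product is $-1$, and in particular if no prime is bad for all three curves, then
$$H^1_f\bigl(\Q,\,V_pE_1\otimes V_pE_2\otimes V_pE_3(-1)\bigr)\ne0 .$$
\end{cor}

For example, this applies to $X_0(11)$, $X_0(14)$ and $X_0(15)$ at $p=13$, where the traces of Frobenius are $4$, $-4$ and $-2$.

The three curves need not be distinct. Suppose that $E_1=E_2$ has no CM, that its conductor is prime to that of $E_3$, and that $L(E_3,1)\neq0$. Then $V$ is the sum of $\mathrm{Sym}^2V_pE_1\otimes V_pE_3(-1)$ and $V_pE_3$. The Selmer group of the second summand vanishes by Kolyvagin's theorem. For $p$ as in the corollary, we conclude that
$$H^1_f\bigl(\Q,\,\mathrm{Sym}^2V_pE_1\otimes V_pE_3(-1)\bigr)\ne0 .$$

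\end{document}
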